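# How far is a random boxed plane partition from its limit shape?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohn, Larsen and Propp showed that a uniformly random plane partition in an $a\times b\times c$ box lies within $o(N)$ of an explicit limit shape, where $N=a+b+c$. We determine the true size of the error. For boxes with comparable sides, the maximal deviation is $(\sqrt2/\pi+o(1))\log N$. We also show that the expected height differs from the limit shape by at most an absolute constant, at every point and for all $a,b,c$, and we prove a sub-Gaussian tail bound with the same uniformity.

## 1. Introduction

### 1.1 Setting

We identify boxed plane partitions with lozenge tilings of the $a,b,c$ hexagon, chosen uniformly at random. In lattice coordinates the hexagon is
$$\{(u,k):\ 0\le k\le a+c,\quad 0\le u\le b+c,\quad -a\le u-k\le b\}.$$
*Row $k$* is the $k$-th horizontal line from the top. Its points with integer $u$ are *vertices*, and those with half-integer $u$ are *sites*. A site holds a *particle* unless it is the centre of a vertical lozenge. Each row has $b$ particles, and the particles form $b$ disjoint paths with steps $u\to u$ and $u\to u+1$. The *height* $H(u,k)$ is the number of particles on row $k$ to the left of the vertex $u$.

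Put $N=a+b+c$ and
$$\alpha=(b+c-u)(b+k-u),\qquad \beta=u(u+a-k),$$
$$q=\tfrac12(\alpha+\beta-bN),\qquad \Delta=\alpha\beta-q^2 .$$
The Euclidean coordinates $(x,y)$ of [CLP] are given by $u=x-y/\sqrt3+(b+c)/2$ and $k=(a+c)/2-2y/\sqrt3$. Substitution shows that the polynomials of that paper are $Q_{a,b,c}=-2\sqrt3\,q$ and $E_{a,b,c}=12\Delta$. In particular, $\{\Delta>0\}$ is the interior of the inscribed ellipse.

Inside the ellipse let
$$\rho=\frac1\pi\arccos\frac{q}{\sqrt{\alpha\beta}}.$$
In the rest of the hexagon let $\rho=0$ where $q>0$ and $\rho=1$ where $q<0$. Outside the hexagon let $\rho=0$. On the hexagon, $1-\rho$ is the density $\mathcal P_{a,b,c}$ of [CLP], and the limit shape is
$$h(u,k)=\int_{-\infty}^u\rho(x,k)\,dx .$$
The height function of [CLP] is $3H-2u+k+c$, so deviations in that normalization are three times ours.

### 1.2 Previous results

The main theorems of [CLP] say that $\mathbb EH-h=o(N)$, and that $\max|H-h|=o(N)$ with high probability, when $a:b:c$ converges to a ratio of positive numbers. The strongest later results that I know of also assume comparable sides.

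* **The mean.** Johansson [Jo] identified the rows with Hahn ensembles. Baik, Kriecherbauer, McLaughlin and Miller [BKMM] obtained the lozenge densities with error $O(1/N)$ away from the boundary of the ellipse. Laslier and Toninelli [LT] proved $\mathbb EH-h=O(1)$ on compact subsets of the rescaled open ellipse, with a constant depending on the subset and on $a:b:c$.
* **The maximal deviation.** Huang [H1] and Aggarwal and Huang [AH] proved $\max|H-h|\le N^\delta$ with overwhelming probability, for every $\delta>0$ and for a large class of polygons.
* **Fluctuations.** Petrov [Pe] proved that $H-\mathbb EH$ converges to a Gaussian free field. This was recently extended to gluings of trapezoids [BoGG] and to general simply connected polygons [H2]. Such convergence suggests a logarithmic maximum, but does not imply it.

Sharp logarithmic maxima are known for several random matrix models [ABB, CFLW], including the two-dimensional field of unitary Brownian motion [BF]. To my knowledge, the corresponding result has not been proved for tilings.

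### 1.3 New results

**Theorem 1 (mean).** *There is an absolute constant $C_0$ such that, for all $a,b,c\ge1$ and every vertex $v$,*
$$|\mathbb EH(v)-h(v)|\le C_0 .$$

Thus the expected number of vertical lozenges on any segment of any row is $\int\mathcal P_{a,b,c}+O(1)$. This includes the arctic boundary, its tangency points, and arbitrarily degenerate boxes.

**Theorem 2 (tails).** *For all $a,b,c\ge 1$, every vertex $v$ and all $t\ge0$,*
$$\mathbb P\big(|H(v)-h(v)|\ge C_0+t\big)\le 2\exp\Big(-\frac{3t^2}{\log (15N)}\Big).$$

**Theorem 3 (maximal deviation).** *Let $N\to\infty$.*

*(i) With no condition on $a:b:c$, for each $\varepsilon>0$,*
$$\mathbb P\Big(\max_v|H(v)-h(v)|>\Big(\frac{\sqrt2}{\pi}+\varepsilon\Big)\log N\Big)\to0 .$$

*(ii) If $\min(a,b,c)\ge\delta_0N$ for a fixed $\delta_0>0$, then*
$$\frac{\max_v|H(v)-h(v)|}{\log N}\longrightarrow\frac{\sqrt2}{\pi}\qquad\text{in probability.}$$
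*Moreover, for each $0<\gamma<1$ and either sign,*
$$\frac{\log\#\{v:\ \pm(H(v)-h(v))\ge\gamma\frac{\sqrt2}{\pi}\log N\}}{\log N}\longrightarrow 2(1-\gamma^2)\qquad\text{in probability.}$$

### 1.4 Method and notation

Each row carries a $2\times2$ matrix difference equation of the type studied by Borodin and Boyarchenko [BB]. It is a matrix form of the discrete loop equation of [BGG]. Its trace and discriminant are, up to constant factors, exactly the polynomials $Q$ and $E$ of [CLP], with no finite-size correction. Together with a positivity property, this equation determines its solution at all scales above the local particle or hole spacing (Proposition 4.2). No separate analysis of edges or tangency points is needed. Other borrowed ideas are credited where they are used.

We write $\lesssim$ and $\asymp$ for inequalities up to constants. In Sections 2–6 these constants are absolute unless another dependence is stated. Throughout,
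$$\kappa=\frac{a+c}2,\qquad \sigma^2=\frac1{2\pi^2},\qquad\text{so that}\quad 2\sigma=\frac{\sqrt2}\pi .$$
For a function $f$ on a row, $X_f$ is the sum of $f$ over the particles of that row. We put $\bar X_f=X_f-\mathbb EX_f$ and $\psi_f(t)=\log\mathbb Ee^{t\bar X_f}$.

## 2. The rows as orthogonal polynomial ensembles

We first recall the structure found in [Jo, Go]. Let $A=a+b-1$ and $B=b+c-1$. Label the site $x$ of row $k$ by $i=x-\frac12$ and $j=b+k-1-i$, so that $0\le i\le B$ and $0\le j\le A$. The row has $b+\min(a,c,k,a+c-k)$ sites. Put
$$w(x)=\binom Bi\binom Aj .$$
Let $\phi_n^k$ be $\sqrt w$ times the $n$-th orthonormal polynomial of $w$ on row $k$.

Define an operator from functions on each row to functions on the next by
$$U\delta_{i,j}=\sqrt{(i+1)(B-i)}\,\delta_{i+1,j}+\sqrt{(j+1)(A-j)}\,\delta_{i,j+1}.$$
For a polynomial $p$ in $i$,
$$U(\sqrt w\,p)=\sqrt w\,\big(ip(i-1)+jp(i)\big),$$
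$$U^*(\sqrt w\,p)=\sqrt w\,\big((B-i)p(i+1)+(A-j)p(i)\big).$$
Neither operation raises the degree. Between rows $k$ and $k+1$, they multiply the leading coefficient of a polynomial of degree $n$ by $b+k-n$ and $N-1-k-n$ respectively. Hence
$$U\phi_n^k=\sqrt{(b+k-n)(N-1-k-n)}\;\phi_n^{k+1},\tag{2.1}$$
where the right side is $0$ if $\phi_n^{k+1}$ does not exist.

The product of the entries of $U$ along a path depends only on its endpoints, and the first and last rows have exactly $b$ sites. So for $f$ on row $k$ and $g$ on row $k'\ge k$, the Lindström–Gessel–Viennot lemma gives
$$\mathbb Ee^{X_f+X_g}=\frac{\det(U^{a+c-k'}e^gU^{k'-k}e^fU^k)}{\det U^{a+c}} .\tag{2.2}$$
Let $P$ be the orthogonal projection onto the span of $\phi_0^k,\dots,\phi_{b-1}^k$. By (2.1) and (2.2), $\mathbb Ee^{X_f}$ is the determinant of $Pe^fP$ on the range of $P$. Thus the particles of the row have law proportional to $\prod_{i<j}(x_i-x_j)^2\prod_i w(x_i)$, and form a determinantal process with kernel $P$.

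The rest of this section holds for *every* positive weight $w$ on the row. We have
$$\operatorname{Var}X_f=\sum_{x<y}|f(x)-f(y)|^2P(x,y)^2=\|(I-P)fP\|_{HS}^2 .\tag{2.3}$$
Dropping one of the two projections gives, for either $\iota\in\{0,1\}$,
$$\operatorname{Var}X_f\le\sum_x|f(x)|^2\,|P(x,x)-\iota| .\tag{2.4}$$

**Lemma 2.1.** *For real $u$ and $r>0$, let*
$$d_r(x,y)^2=\frac{4r^2(x-y)^2}{((x-u)^2+r^2)((y-u)^2+r^2)} .$$
*Then $\sum_{x<y}d_r(x,y)^2P(x,y)^2\le1$. Consequently, at every vertex and for all real $\lambda$,*
$$\log\mathbb Ee^{\lambda(H-\mathbb EH)}\le\frac{\lambda^2}{12}\log(15N).\tag{2.5}$$

*Proof.* Take $f(x)=(x-u+\mathrm ir)/(x-u-\mathrm ir)$. Then $|f|=1$ and $|f(x)-f(y)|=d_r(x,y)$. If a polynomial $p$ of degree less than $b$ vanishes at $u+\mathrm ir$, then $fp$ is a polynomial of degree less than $b$. So $(I-P)fP$ has rank at most one and norm at most one. The first claim follows from (2.3).

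Now let $u$ be a vertex and let $x<u<y$ be sites. For $r=e^t\sqrt{(u-x)(y-u)}$,
$$d_r(x,y)^2=\frac{4(x-y)^2}{(x-y)^2+4(u-x)(y-u)\sinh^2t}\ge\frac4{\cosh^2t}.$$
Integrate the first claim against $dr/r$ over $[1/(2e),eN]$. For each pair $x<u<y$ this range contains $|t|\le1$. Therefore $8\tanh(1)\operatorname{Var}H\le\log(2e^2N)$, and so $\operatorname{Var}H\le\frac16\log(15N)$.

The second derivative of the left side of (2.5) is the variance of $H$ for the weight $we^{\lambda 1_{x<u}}$. That variance obeys the same bound, which proves (2.5). ∎

Theorem 2 follows from Theorem 1, (2.5) and Chernoff's bound.

The next lemma is a complex version of an estimate of Breuer and Duits [BD].

**Lemma 2.2.** *If $f$ is real and $|f|\le\Lambda$, then $\psi_f$ extends holomorphically to the strip $|\operatorname{Im}t|<1/\Lambda$. In this strip, $|\psi_f(t)|\le C(\Lambda,t_0)\operatorname{Var}X_f$ for $|t|\le t_0$.*

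*Proof.* We have $\mathbb Ee^{tX_f}=\det\mathcal M$, where $\mathcal M=Pe^{tf}P+I-P$. Since $\operatorname{Re}e^{tf}\ge e^{-\Lambda|t|}\cos1$, the operator $\mathcal M$ is invertible with $\|\mathcal M^{-1}\|\le e^{\Lambda|t|}/\cos 1$.

The operator $\tilde P=e^{tf}P\mathcal M^{-1}P$ is idempotent, and differentiation gives
$$\psi_f''=\operatorname{tr}(f^2\tilde P-f\tilde Pf\tilde P)=-\tfrac12\operatorname{tr}\big([f,\tilde P]^2\big).$$
By the Leibniz rule, $\|[f,\tilde P]\|_{HS}\le C(\Lambda,t_0)\|[f,P]\|_{HS}$. Finally, $\|[f,P]\|_{HS}^2=2\operatorname{Var}X_f$ and $\psi_f(0)=\psi_f'(0)=0$. ∎

## 3. The limit shape on a row

On the first and last rows $H=h$. In Sections 3–6 we fix a row with $0<k<a+c$, and regard $\alpha,\beta,q,\Delta$ as polynomials in a complex variable $z$.

Let $t_1\le t_2$ be the roots of $\beta$ and $t_3\le t_4$ the roots of $\alpha$. The row is $[t_2,t_3]$, and $N/2\le t_4-t_1\le N$. Since the ellipse is inscribed in the hexagon,
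$$\Delta=\kappa^2(z-r_1)(r_2-z)\qquad\text{with}\quad t_2\le r_1<r_2\le t_3 .$$
Let $R=\kappa\sqrt{(z-r_1)(z-r_2)}$, with $R\sim\kappa z$ at infinity. Then $q^2-R^2=\alpha\beta$.

**Lemma 3.1.** *The function $s_0(z)=\int\frac{\rho(x)\,dx}{z-x}$ satisfies*
$$\alpha e^{s_0}=q-R,\qquad \beta e^{-s_0}=q+R .$$
*Also, $\int\rho=b$.*

*Proof.* We have $2q(0)=(b+c)k-ab$ and $2q(k-a)=aN-(a+b)k$. Hence $2q(t_1)\ge ac>0$. By central symmetry of the hexagon, $q(t_4)>0$ as well.

The function
$$\omega=\frac{q-R}\alpha=\frac\beta{q+R}=1+\frac bz+O(z^{-2})$$
has no zeros or poles in the upper half-plane. We follow its argument along the real axis from above.

On $(-\infty,t_3)$, $\omega$ is finite and has nonpositive imaginary part. It can vanish only at a root of $\beta$. It does not vanish at $t_1$, because $R(t_1)\le0$. Any zero at $t_2$ therefore has order at most one. So the argument, starting from $0$ at $-\infty$, stays in $[-\pi,0]$, and it equals $-\pi\rho$.

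On $(t_3,\infty)$, $\omega$ is real, finite and nonzero, because $q(t_4)+R(t_4)>0$. Its argument there is $0$.

Thus $\log\omega$ vanishes at infinity, has at worst logarithmic singularities on the real axis, and has imaginary part $-\pi\rho$ there. Cauchy's formula gives $\log\omega=s_0$. The coefficient of $1/z$ gives $\int\rho=b$. ∎

For $z=u+\mathrm i\eta$ with $u\in[r_1,r_2]$ and $\eta>0$, define the control parameter
$$\epsilon(z)=\frac1\eta\Big(1+\frac{|\alpha\beta|^{1/2}}{|R|}\Big).$$
From $q^2-R^2=\alpha\beta$ we get
$$|q|+|R|\asymp\eta\,\epsilon\,|R|.\tag{3.1}$$

**Lemma 3.2.** *Fix $u\in[r_1,r_2]$ and regard $\epsilon$ as a function of $\eta$.*

*(a) It is strictly decreasing. For $\eta\le\eta'\le N$ we have $\epsilon(\eta')\lesssim\epsilon(\eta)\sqrt{\eta/\eta'}$. For $\eta\ge N$ we have $\epsilon(\eta)\le3/\kappa$.*

*(b) For each $\eta$ there is $\iota\in\{0,1\}$ such that*
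$$\int_{t_2}^{t_3}|\rho(x)-\iota|\,\frac{\eta^2\,dx}{|z-x|^2}\lesssim\frac1{\epsilon(z)} .$$

*Proof.* (a) Write
$$\frac{|\alpha\beta|}{\eta^2|R|^2}=\frac1{\kappa^2}\cdot\frac{|z-t_2|}{|z-r_1|}\cdot\frac{|z-t_3|}{|z-r_2|}\cdot\frac{|z-t_1|}\eta\cdot\frac{|z-t_4|}\eta .$$
Each of the last four factors is nonincreasing in $\eta$, and is at most $\sqrt2$ for $\eta\ge N$. One of $u-t_1$ and $t_4-u$ is at least $N/4$. The corresponding factor is $\asymp N/\eta$ for $\eta\le N$. This proves (a).

(b) Let $\tilde\rho=\frac12(1_{[t_1,t_4]}+1_{[t_2,t_3]})-\rho$. This function takes values in $[0,1]$ and equals $1-\rho$ on the row. By Lemma 3.1,
$$\frac{q+R}{q-R}=\exp\Big(2\int\frac{\tilde\rho(x)\,dx}{z-x}\Big).$$
So $-2\Theta$ is an argument of the left side, where $\Theta=\int\tilde\rho(x)\,\eta|z-x|^{-2}dx\in[0,\pi]$.

If $\eta\epsilon$ is large, (3.1) gives $|R/q|\lesssim1/(\eta\epsilon)$, and hence $\min(\Theta,\pi-\Theta)\lesssim1/(\eta\epsilon)$. If $\eta\epsilon$ is bounded, the last inequality is trivial. Since $\pi-\Theta$ is the same integral with $1-\tilde\rho$ in place of $\tilde\rho$, (b) follows. ∎

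## 4. The difference equation

Let $\pi_n$ be the monic orthogonal polynomials of $w$. Define a vector $\Phi$ and a $2\times2$ matrix $Y$, given by its two columns:
$$\Phi=\begin{pmatrix}\pi_b\\ \pi_{b-1}/\|\pi_{b-1}\|_w^2\end{pmatrix},\qquad Y(z)=\Big(\Phi(z),\ \sum_x\frac{w(x)\Phi(x)}{z-x}\Big).$$
By orthogonality, $Y=\hat Y\operatorname{diag}(z^b,z^{-b})$ with $\hat Y=I+Y_1/z+O(z^{-2})$. Near a site $x$,
$$Y(z)=(\text{holomorphic})\cdot\begin{pmatrix}1&w(x)/(z-x)\\0&1\end{pmatrix}.\tag{4.1}$$
Hence $\det Y=1$ and $\operatorname{tr}Y_1=0$.

Put $\mathsf D=\operatorname{diag}(1,-1)$, $\Sigma=Y\mathsf DY^{-1}$ and $\Pi=\frac12(I+\Sigma)$. Computing residues from (4.1) gives
$$\Sigma(z)=\mathsf D+2\sum_x\frac{w(x)\,\Phi(x)\Phi(x)^T\mathsf J}{z-x},\qquad \mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\tag{4.2}$$
The Christoffel–Darboux formula gives
$$s(z):=\sum_x\frac{P(x,x)}{z-x}=(Y^{-1}Y')_{11}.\tag{4.3}$$

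A *change of frame* replaces $Y$ by $gY$, where $g$ is a constant real matrix with $\det g=\pm1$. It conjugates $\Sigma$ and preserves (4.3). In (4.2), it replaces $\mathsf D$ by a real matrix, $\Phi$ by $g\Phi$, and $\mathsf J$ by $\pm\mathsf J$. So in every frame
$$\|\Sigma'(z)\|\le2\sum_x\frac{w(x)|\Phi(x)|^2}{|z-x|^2}=\frac{|\operatorname{Im}\operatorname{tr}(\Sigma\mathsf J)|}{|\operatorname{Im}z|}\le\frac{2\|\Sigma(z)\|}{|\operatorname{Im}z|}.\tag{4.4}$$

For any function $F$, write $F_\pm(z)=F(z\pm\frac12)$ and $\nabla F=F_+-F_-$.

**Lemma 4.1.** *The matrix $M=Y_+\operatorname{diag}(\alpha,\beta)Y_-^{-1}$ equals $qI+L$, where $L$ is a real traceless matrix polynomial of degree one with $L^2=R^2I$. In the original frame, $L=-\kappa z\mathsf D+O(1)$.*

*Proof.* Extend $w$ by zero off the row. Then $\beta w_+=\alpha w_-$ at every integer. By (4.1), this is exactly the condition that $M$ have no poles. So $M$ is a polynomial.

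At infinity, $M=\hat Y_+\operatorname{diag}(\alpha\varpi,\beta/\varpi)\hat Y_-^{-1}$, where
$$\varpi=\Big(\frac{z+1/2}{z-1/2}\Big)^b=1+\frac bz+\frac{b^2}{2z^2}+O(z^{-3}).$$
We also have $\hat Y_-^{-1}\hat Y_+=I-Y_1z^{-2}+O(z^{-3})$ and $\alpha-\beta=-(N+b)z+O(1)$. Therefore
$$\operatorname{tr}M=\alpha+\beta-b(N+b)+b^2=2q .$$
The same expansions show that $M=\operatorname{diag}(\alpha\varpi,\beta/\varpi)+O(1)$, so its traceless part is $-\kappa z\mathsf D+O(1)$. Finally, $\det M=\alpha\beta$ gives $\det L=-R^2$. ∎

The real matrices $L(r_1)$ and $L(r_2)$ are nilpotent. They are nonzero and have different kernels, since $\det L\not\equiv0$. Taking these kernels as coordinate axes gives, for every $\tau>0$, a frame in which
$$\Sigma_0:=-\frac LR=-\frac\kappa R\begin{pmatrix}0&\tau(z-r_1)\\ \tau^{-1}(z-r_2)&0\end{pmatrix}.\tag{4.5}$$
Note that $\Sigma_0^2=I$ and $\Sigma_0(\infty)=\Sigma(\infty)$.

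**Proposition 4.2.** *There is an absolute constant $\epsilon_0\in(0,1)$ with the following property. Let $z_*=u+\mathrm i\eta$ with $u\in[r_1,r_2]$ and $\epsilon:=\epsilon(z_*)\le\epsilon_0$. In the frame with $\tau^2=|z_*-r_2|/|z_*-r_1|$,*
$$\|\Sigma(z)-\Sigma_0(z)\|\lesssim\epsilon\qquad\text{for }|z-z_*|\le\eta/2.\tag{4.6}$$
*Moreover,*
$$|\nabla s(z_*)-s_0'(z_*)|\lesssim\epsilon/\eta^2.\tag{4.7}$$

*Proof of (4.6).* Note that $1/\eta\le\epsilon$. On the disc $|z-z_*|\le\eta/2$, each linear factor with a real root is comparable in modulus to its value at $z_*$. Hence $\|\Sigma_0\|\asymp1$ and $|q/R|\lesssim\eta\epsilon$ on the disc.

Let $m=\|\Sigma(z_*)\|$. By (4.4) and Gronwall's inequality, $\|\Sigma\|\lesssim m$ on the concentric disc of radius $3\eta/4$. Put $S=\frac12(\Sigma_++\Sigma_-)$. On the smaller disc, (4.4) then gives
$$\|\nabla\Sigma\|+\|S-\Sigma\|\lesssim m/\eta .$$

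By the definition of $M$, we have $\Sigma_+M=M\Sigma_-$. Anticommutators of traceless $2\times2$ matrices are scalar, so the traceless part of this identity is
$$q\,\nabla\Sigma=[L,S].$$
Write $S=\xi\Sigma_0+\Gamma$ with $\xi=\frac12\operatorname{tr}(\Sigma_0S)$. Then $\Gamma$ anticommutes with $\Sigma_0$, and the last display becomes
$$\Gamma=-\frac q{2R}\,\Sigma_0\nabla\Sigma=O(\epsilon m).\tag{4.8}$$

Since $\Sigma_\pm^2=I$, we have $\xi^2I+\Gamma^2+\frac14(\nabla\Sigma)^2=I$. Thus $\xi^2=1+O(\epsilon^2m^2)$. Evaluating at $z_*$ gives $m\lesssim1+\epsilon m$, so $m\lesssim1$ if $\epsilon_0$ is small. Hence $\xi=\pm1+O(\epsilon^2)$.

It remains to fix the sign. The function $\xi$ is continuous, does not depend on the frame, and tends to $1$ at infinity. By Lemma 3.2(a), the argument just given applies at every point vertically above $z_*$. So the sign is $+$, and (4.6) follows.

*Proof of (4.7).* We now evaluate at $z_*$. By (4.6) and Cauchy's estimate, $\nabla\Sigma=\Sigma_0'+O(\epsilon/\eta)$. Hence (4.8) gives
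$$S=\Sigma_0-\frac q{2R}\Sigma_0\Sigma_0'+O(\epsilon^2),$$
and also
$$\Sigma_-\Sigma_+=I+\Sigma_-\nabla\Sigma=I+\Sigma_0\Sigma_0'+O(\epsilon^2).$$
The matrix $\Sigma_0\Sigma_0'$ is diagonal and traceless. So, for either sign,
$$W:=\tfrac14(I\pm\Sigma_-)(I\pm\Sigma_+)=\tfrac12(I\pm\Sigma_0)+(\text{diagonal traceless})+O(\epsilon^2).$$

Choose the sign for which $\mu=q\mp R$ has the larger modulus at $z_*$. By (3.1) and Cauchy's estimate, $|\mu|\asymp\eta\epsilon|R|$ and $|\mu'|\lesssim|\mu|/\eta$.

We have $M=\mu I+K$ with $K=\pm R(I\mp\Sigma_0)$. The product of $K$ or $K'$ with $I\pm\Sigma_0$, or with a diagonal traceless matrix, has trace zero. Also $\|K\|+\eta\|K'\|\lesssim|R|$ and $\operatorname{tr}W=1+O(\epsilon^2)$. Therefore
$$\frac{\operatorname{tr}WM'}{\operatorname{tr}WM}=\frac{\mu'\operatorname{tr}W+O(\epsilon^2|R|/\eta)}{\mu\operatorname{tr}W+O(\epsilon^2|R|)}=\frac{\mu'}\mu+O\Big(\frac\epsilon{\eta^2}\Big).\tag{4.9}$$

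Suppose the upper sign was chosen. Let $y$ be the first column of $Y$ and $\tilde y$ the first row of $Y^{-1}$. Then $\Pi=y\tilde y$, $s=\tilde yy'$, $My_-=\alpha y_+$ and $\tilde y_+M=\alpha\tilde y_-$. Differentiating $My_-=\alpha y_+$ and multiplying by $\tilde y_+$ gives
$$\frac{\operatorname{tr}WM'}{\operatorname{tr}WM}=\frac{\tilde y_+M'y_-}{\tilde y_+My_-}=\frac{\alpha'}\alpha+\nabla s .$$
By Lemma 3.1, $\mu'/\mu=\alpha'/\alpha+s_0'$. So (4.9) is (4.7).

For the lower sign, use the second column and row instead. The two quantities compared in (4.9) are then $\beta'/\beta-\nabla s$ and $\beta'/\beta-s_0'$. ∎

## 5. Proof of Theorem 1

Let $\rho_1$ equal $P(x,x)$ on the unit interval centred at each site $x$, and $0$ off the row. Put
$$\mathcal E(u)=\int_{-\infty}^u(\rho_1-\rho).$$
This function vanishes off the row and equals $\mathbb EH-h$ at vertices.

On the row, $1-\rho_1$ and $1-\rho$ are nonnegative and have the same integral, which is at most $\min(a,c)$. So $|\mathcal E|\le\kappa$, and we may assume $\kappa\ge3/\epsilon_0$. By Lemma 3.2(a), for each $u\in[r_1,r_2]$ there is then a unique $\eta_0=\eta_0(u)\in[1,N]$ with
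$$\epsilon(z_0)=\epsilon_0,\qquad z_0=u+\mathrm i\eta_0 .$$

Let $F(z)=\int\frac{\mathcal E(x)\,dx}{z-x}$. Then
$$F'(z)=\int\frac{(\rho_1-\rho)(x)\,dx}{z-x},\qquad F''=\nabla s-s_0' .$$
By (4.7), Lemma 3.2(a) and the bound $|\mathcal E|\le\kappa$,
$$|F''(u+\mathrm i\eta)|\lesssim\begin{cases}\eta_0^{1/2}\eta^{-5/2},&\eta_0\le\eta\le N,\\ \kappa^{-1}\eta^{-2},&N\le\eta\le\kappa N,\\ \kappa N\eta^{-3},&\eta\ge\kappa N.\end{cases}$$
Integrating from infinity gives
$$|F(z_0)|+\eta_0|F'(z_0)|\lesssim\int_{\eta_0}^\infty\eta\,|F''(u+\mathrm i\eta)|\,d\eta\lesssim1.\tag{5.1}$$

Take $\iota$ from Lemma 3.2(b) at $z_0$. The functions $\rho-\iota$ and $\rho_1-\iota$ have the same constant sign. The bound on $\eta_0\operatorname{Im}F'(z_0)$ therefore transfers Lemma 3.2(b) from $\rho$ to $\rho_1$. In particular,
$$\int_{[t_2,t_3]\cap[u-2\eta_0,\,u+2\eta_0]}\big(|\rho-\iota|+|\rho_1-\iota|\big)\lesssim1.\tag{5.2}$$
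So $\mathcal E$ varies by $O(1)$ on $[u-2\eta_0,u+2\eta_0]$.

We finish with a smoothing argument like that of Bai [Ba]. On each of $(t_2,r_1)$ and $(r_2,t_3)$, the density $\rho$ is identically $0$ or identically $1$, so $\mathcal E$ is monotone there. Hence $D=\max|\mathcal E|$ is attained at some $u\in[r_1,r_2]$. The Poisson kernel at the corresponding $z_0$ gives mass $\frac2\pi\arctan2>0.7$ to $[u-2\eta_0,u+2\eta_0]$. Thus
$$\frac1\pi|\operatorname{Im}F(z_0)|\ge0.7D-0.3D-O(1).$$
By (5.1), $D\lesssim1$. This proves Theorem 1, and hence Theorem 2. ∎

## 6. Sharp exponential moments

### 6.1 Cumulants

Let $G(z)=\sum_i(z-x_i)^{-1}$, summed over the particles of the row. Let $\mathcal C_m(z_1,\dots,z_m)$ be the joint cumulant of $G(z_1),\dots,G(z_m)$. The following formula is due to Bergère and Eynard [BE]. We include a short proof for discrete weights.

**Lemma 6.1.** *For $m\ge2$ and distinct nonreal $z_1,\dots,z_m$,*
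$$\mathcal C_m=-\sum\frac{\operatorname{tr}\big(\Pi(z_{i_1})\cdots\Pi(z_{i_m})\big)}{(z_{i_1}-z_{i_2})(z_{i_2}-z_{i_3})\cdots(z_{i_m}-z_{i_1})}-\frac{1_{m=2}}{(z_1-z_2)^2},$$
*where the sum runs over the $(m-1)!$ cyclic orders. If $m\ge3$ and every trace is replaced by $1$, the sum vanishes.*

*Proof.* Multiply $w(x)$ by $e^{t/(\zeta-x)}$, and let a dot denote $\partial_t$ at $t=0$. This derivative takes $\mathcal C_m$ to $\mathcal C_{m+1}$, with new variable $\zeta$. Comparing poles by (4.1), and values at infinity, gives
$$\dot Y(z)Y(z)^{-1}=\frac{\Pi(z)-\Pi(\zeta)}{z-\zeta}.$$
It follows that
$$\dot s(z)=\frac{\operatorname{tr}(\Pi(z)\Pi(\zeta))-1}{(z-\zeta)^2},\qquad\dot\Pi(z)=\frac{[\Pi(z),\Pi(\zeta)]}{z-\zeta}.$$
The first identity is the case $m=2$. By the second, differentiating a trace inserts $\Pi(\zeta)$ between each pair of neighbours $\Pi(z_i),\Pi(z_j)$, with coefficient
$$\frac1{z_i-\zeta}-\frac1{z_j-\zeta}=\frac{z_i-z_j}{(z_i-\zeta)(\zeta-z_j)}.$$
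This gives the induction step. These coefficients sum to zero around a cycle, which gives the last claim. ∎

### 6.2 Gaussian behaviour between two scales

Assume $\kappa\ge3/\epsilon_0$ and fix $u\in[r_1,r_2]$. Put
$$\ell=\max\big(\eta_0,\ \min(u-r_1,r_2-u)\big),\qquad\theta_p(x)=\frac12+\frac1\pi\arctan\frac{u-x}p .$$

**Proposition 6.2.** *Fix $\Lambda$. Let $n\le\Lambda$, let $\eta_0\le p_0\le\dots\le p_n\le\ell$, and let*
$$f=\sum_{j=1}^n\lambda_j(\theta_{p_{j-1}}-\theta_{p_j}),\qquad\lambda_j\in[-\Lambda,\Lambda].$$
*Let $g$ be real with $\sup|g|+\operatorname{Var}X_g\le\Lambda$. Then, with an error bound depending only on $\Lambda$ and $N$,*
$$\log\mathbb Ee^{\bar X_{f+g}}=\frac{\sigma^2}2\sum_{j=1}^n\lambda_j^2\log\frac{p_j}{p_{j-1}}+o(\log N).$$

*Proof.* If $\ell=\eta_0$, then $f=0$ and Lemma 2.2 applies. So assume $\ell>\eta_0$. Constants in this proof may depend on $\Lambda$ and $m$.

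*Step 1: $\Pi$ is nearly constant in each half-plane.* Use the frame with $\tau^2=(r_2-u)/(u-r_1)$. For $\eta_0\le\eta\le\ell$, this $\tau$ is within a bounded factor of the one in Proposition 4.2.

The matrix $S_0=\Sigma_0(u+\mathrm i0)$ is purely imaginary and satisfies $S_0^2=I$. Also $\Sigma(\bar z)=\overline{\Sigma(z)}$. Let $\eta$ be real with $\eta_0\le|\eta|\le\ell$, and let $|z-u-\mathrm i\eta|\le|\eta|/2$. By (4.5), (4.6) and Lemma 3.2(a),
$$\Pi(z)=\tfrac12\big(I+\operatorname{sgn}(\eta)S_0\big)+O(\Omega(\eta)),\qquad\Omega(\eta)=\sqrt{\frac{\eta_0}{|\eta|}}+\frac{|\eta|}\ell .\tag{6.1}$$
A product of the leading matrices has trace $1$ if all the signs agree, and trace $0$ otherwise.

Substitute the leading matrices into Lemma 6.1, and call the result $\mathcal C_m^0$. It equals $-(z_1-z_2)^{-2}$ if $m=2$ and the two points lie in opposite half-planes. In all other cases it is $0$.

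*Step 2: the error in the cumulants.* We claim that at the points $z_j=u+\mathrm i\eta_j$ with $\eta_0\le|\eta_j|\le\ell$,
$$|\mathcal C_m-\mathcal C_m^0|\lesssim\sum_{\text{cyclic orders}}\frac{\Omega(\eta_1)+\dots+\Omega(\eta_m)}{(|\eta_{i_1}|+|\eta_{i_2}|)\cdots(|\eta_{i_m}|+|\eta_{i_1}|)}.\tag{6.2}$$
By (6.1), this bound holds at any points $z_j$ in the discs of Step 1 that satisfy $|z_i-z_j|\gtrsim|\eta_i|+|\eta_j|$ for all $i\ne j$.

To reduce to that case, put $z_j(\zeta)=u+\mathrm i\eta_je^{j\zeta}$. Choose a radius in $[\frac1{20m},\frac1{10m}]$ at distance $\gtrsim1$ from all the numbers $\big|\log|\eta_i/\eta_j|\big|/|i-j|$. For $\zeta$ on the circle of that radius, the points $z_j(\zeta)$ lie in the discs and are separated as required. The function $\mathcal C_m-\mathcal C_m^0$ is holomorphic in $\zeta$ inside the circle. The maximum principle gives (6.2) at $\zeta=0$.

*Step 3: integration.* Let $\lambda(\eta)=\lambda_j$ for $p_{j-1}<|\eta|<p_j$, and let $\lambda(\eta)=0$ otherwise. Then
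$$X_f=\frac1{2\pi}\int_{\mathbb R}\lambda(\eta)\,G(u+\mathrm i\eta)\,d\eta .$$
In the variables $y_j=\log|\eta_j|$, the measure $\prod d\eta_j$ divided by a denominator of (6.2) is
$$\frac{dy_1\cdots dy_m}{\prod2\cosh\frac12(y_i-y_j)},$$
where the product runs over neighbours in the cycle. Hence the integral of (6.2) is $\lesssim\int_{\eta_0}^\ell\Omega(\eta)\,d\eta/\eta\lesssim1$.

So the $m$-th cumulant of $X_f$ is $O(1)$ for each $m\ge3$, and
$$\operatorname{Var}X_f=\sigma^2\int_0^\infty\!\!\int_0^\infty\frac{\lambda(\eta)\lambda(\eta')}{(\eta+\eta')^2}\,d\eta\,d\eta'+O(1)=\sigma^2\sum_j\lambda_j^2\log\frac{p_j}{p_{j-1}}+O(1).$$

*Step 4: from cumulants to exponential moments.* By Lemma 2.2, the functions
$$\frac{\psi_f(t)-\frac12t^2\operatorname{Var}X_f}{\log N}$$
are holomorphic and locally uniformly bounded on a fixed strip around $\mathbb R$. By Step 3, along any sequence of admissible data with $N\to\infty$, each of their Taylor coefficients at $0$ tends to $0$. By Montel's theorem, they tend to $0$ locally uniformly on the whole strip.

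Finally, for conjugate exponents $t,t'$, Hölder's inequality gives
$$t\,\psi_f(1/t)-\frac t{t'}\psi_g(-t'/t)\le\psi_{f+g}(1)\le\frac{\psi_f(t)}t+\frac{\psi_g(t')}{t'}.$$
For fixed $t$, the terms containing $g$ are bounded by Lemma 2.2. Let $N\to\infty$ and then $t\downarrow1$. ∎

### 6.3 The remaining scales

Call $g$ *negligible* if $\sup|g|+\operatorname{Var}X_g\lesssim1$. We use three kinds of bounded negligible functions.

1. Lipschitz functions with equal limits at $\pm\infty$ and $|g'(x)|\lesssim p/(p^2+(x-u)^2)$ for some $p>0$. They satisfy $|g(x)-g(y)|\lesssim d_p(x,y)$, so Lemma 2.1 applies.
2. Functions supported in $[u-\eta_0,u+\eta_0]$. Here we use (2.4) and (5.2).
3. Functions supported to the left of $r_1$. Here we use (2.4) and the bound $\sum_{x\le r_1}|P(x,x)-\iota|\le|\mathcal E(r_1)|+1\lesssim1$, where $\iota$ is the value of $\rho$ on $(t_2,r_1)$. The same holds to the right of $r_2$.

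Let $\chi=1_{x<u}$. Let $\varphi_p$ be the continuous function that equals $1$ for $x\le u-p$, equals $\frac12$ for $|x-u|\le p/2$, equals $0$ for $x\ge u+p$, and is linear in between.

**Lemma 6.3.** *The following functions are negligible: $\varphi_p-\theta_p$ for any $p>0$; $\chi-\varphi_p$ for $p\le\eta_0$; and $\varphi_\ell$.*

*Proof.* The first is of kind 1 and the second of kind 2.

For the third, suppose $u-r_1\le\ell$. Let $g$ equal $1$ for $x\le u-2\ell$ and $0$ for $x\ge u-\ell$, and be linear in between. Then $g$ is of kind 3 and $\varphi_\ell-g$ is of kind 1. Otherwise $r_2-u\le\ell$, and the symmetric argument applies to $1-\varphi_\ell$, which has the same variance. ∎

### 6.4 The upper bounds in Theorem 3

Let $u\in[r_1,r_2]$ be a vertex, so that $H=X_\chi$. By Lemma 6.3, $\chi$ is $\theta_{\eta_0}-\theta_\ell$ plus a negligible function. Since $\ell/\eta_0\le N$, Proposition 6.2 gives, for each fixed real $\lambda$,
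$$\log\mathbb Ee^{\lambda(H-\mathbb EH)}\le\Big(\frac{\sigma^2\lambda^2}2+o(1)\Big)\log N.\tag{6.3}$$
If $u\notin[r_1,r_2]$, then $\chi$ or $1-\chi$ is of kind 3. If $\kappa<3/\epsilon_0$, then $\operatorname{Var}H\le\kappa\lesssim1$ by (2.4). In both cases (6.3) follows from Lemma 2.2. So (6.3) holds uniformly over all boxes and all vertices.

For $\gamma>0$, take $\lambda=\pm2\gamma/\sigma$ and use Theorem 1. This gives
$$\mathbb P\big(|H(v)-h(v)|\ge2\sigma\gamma\log N\big)\le N^{-2\gamma^2+o(1)}.$$
There are at most $N^2$ vertices. For $\gamma>1$, a union bound proves Theorem 3(i). For $\gamma<1$, Markov's inequality gives the upper bound on the number of vertices in Theorem 3(ii).

## 7. Decoupling

From now on $\min(a,b,c)\ge\delta_0N$, $N$ is large, and constants may depend on $\delta_0$. Distances are measured in the sup norm of $(u,k)$.

Let $\mathcal S$ be the square of side $\delta_1N$ around the centre of the hexagon, where $\delta_1>0$ is small in terms of $\delta_0$. At the centre $\Delta=abcN/4$, so $\Delta\asymp N^4$ on $\mathcal S$. It follows that on $\mathcal S$,
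$$\eta_0\asymp1,\qquad\ell\asymp N.\tag{7.1}$$

The next lemma is an analogue of the multiplicative decoupling used in [BF].

**Lemma 7.1.** *Let $f$ and $g$ be real functions bounded by $\Lambda$, supported on disjoint sets of sites $\mathcal I,\mathcal I'\subset\mathcal S$ in rows $k$ and $k'$. Suppose that $k=k'$ or $|k-k'|\ge\log^2N$. Then*
$$\mathbb Ee^{X_f+X_g}\le\mathbb Ee^{X_f}\;\mathbb Ee^{X_g}\,\exp\Big(\frac{C(\Lambda,\delta_0)\min(|\mathcal I|,|\mathcal I'|)}{\operatorname{dist}(\mathcal I,\mathcal I')}\Big).$$

*Proof.* We may assume $\tau=k'-k\ge0$. Primes refer to row $k'$.

*Step 1: a determinant formula.* Let $T$ be the multiple of $U^\tau$ for which $T\phi_n=\nu_n\phi_n'$ with $\nu_b=1$. By (2.1), $0\le\nu_{n+1}\le e^{-\tau/(2N)}\nu_n$. Define operators by their kernels:
$$\hat T(y,x)=\sum_{n\ge b}\nu_n\phi_n'(y)\phi_n(x),\qquad\check T(x,y)=\sum_{n<b}\nu_n^{-1}\phi_n(x)\phi_n'(y).$$
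Let $\mathcal M_f=Pe^fP$ and $\mathcal M_g=P'e^gP'$, acting on the ranges of $P$ and $P'$. Their inverses have norm at most $e^\Lambda$.

By (2.1) and (2.2), $\mathbb Ee^{X_f+X_g}$ is the determinant of $\check Te^gTe^f$ on the range of $P$. Since $T=TP+\hat T$,
$$P'e^gTe^fP=\mathcal M_gT\mathcal M_f+P'(e^g-1)\hat T(e^f-1)P.$$
Factoring out the first term gives
$$\frac{\mathbb Ee^{X_f+X_g}}{\mathbb Ee^{X_f}\,\mathbb Ee^{X_g}}=\det\big(I+(e^f-1)\mathcal M_f^{-1}\check T\mathcal M_g^{-1}P'(e^g-1)\hat T\big).$$
Put $\mathcal B_f=(e^f-1)-(e^f-1)\mathcal M_f^{-1}P(e^f-1)$, and define $\mathcal B_g$ in the same way. Because $\mathcal M_f=P+P(e^f-1)P$, and likewise for $g$, the determinant equals $\det(I+\mathcal B_f\check T\mathcal B_g\hat T)$.

The operators $\mathcal B_f$ and $\mathcal B_g$ have norms bounded in terms of $\Lambda$. They are supported on $\mathcal I\times\mathcal I$ and $\mathcal I'\times\mathcal I'$. The inequality $|\det(I+K)|\le e^{\|K\|_1}$ therefore bounds the ratio by
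$$\exp\big(C(\Lambda)\,\|1_{\mathcal I}\check T1_{\mathcal I'}\|_{HS}\,\|1_{\mathcal I'}\hat T1_{\mathcal I}\|_{HS}\big).$$
It now suffices to prove that, for distinct sites $(x,k)$ and $(y,k')$ in $\mathcal S$,
$$|\hat T(y,x)|+|\check T(x,y)|\lesssim\frac1{\tau+|x-y|}.\tag{7.2}$$

*Step 2: the size of $\phi_n$.* Our polynomials are Hahn polynomials with parameters $-B-1$, $-A-1$ and $t=b+k-1$. By [KLS, §9.5],
$$x\phi_n=\mathfrak a_{n+1}\phi_{n+1}+\mathfrak b_n\phi_n+\mathfrak a_n\phi_{n-1},$$
with $\mathfrak a_n^2=D_{n-1}^+D_n^-$ and $\mathfrak b_n=D_n^++D_n^-+\frac12$. Here, with $m=A+B$,
$$D_n^+=\frac{(m+1-n)(B-n)(t-n)}{(m+1-2n)(m-2n)},\qquad D_n^-=\frac{n(A+1-n)(m+1-t-n)}{(m+2-2n)(m+1-2n)}.$$
For rows meeting $\mathcal S$ and $|n-b|\le\delta_1N$, every factor in these formulas is $\asymp N$. So $\mathfrak a_n\asymp N$, and $\mathfrak a_n$ and $\mathfrak b_n$ are $O(1)$-Lipschitz in $(n,k)$.

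At $n=b$ and $k=\kappa$ the formula gives $\mathfrak b_n=(b+c)/2+O(1)$, and $(b+c)/2$ is the $u$-coordinate of the centre. Hence, for small $\delta_1$, the number $y_n=(x-\mathfrak b_n)/\mathfrak a_n$ lies in $[-1,1]$ whenever $(x,k)\in\mathcal S$ and $|n-b|\le\delta_1N$.

The form $\phi_n(x)^2+\phi_{n-1}(x)^2-y_n\phi_n(x)\phi_{n-1}(x)$ is then comparable to $\phi_n(x)^2+\phi_{n-1}(x)^2$. By the recurrence, it changes by a factor $1+O(1/N)$ when $n$ increases by one. Since $\sum_n\phi_n(x)^2=1$, we conclude that
$$\phi_n(x)^2\lesssim1/N\qquad\text{for }(x,k)\in\mathcal S,\ |n-b|\le\delta_1N.\tag{7.3}$$

*Step 3: proof of (7.2).* If $\tau=0$, then (7.2) follows from (7.3) and the Christoffel–Darboux formula.

Suppose $\tau\ge\log^2N$. By Cauchy–Schwarz, the terms with $|n-b|>\delta_1N/2$ contribute at most $e^{-\delta_1\tau/4}\lesssim1/N$ to either kernel. The rest of either kernel has the form
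$$\mathcal K=\sum_n\gamma_n\phi_n(x)\phi_n'(y),\qquad\gamma_n\ge0,\quad\sum_n\gamma_n\lesssim\frac N\tau,\quad\sum_n|\gamma_n-\gamma_{n-1}|\le2 .$$
By (7.3), $|\mathcal K|\lesssim1/\tau$. The recurrences on the two rows give
$$\begin{aligned}(x-y)\mathcal K=\sum_n\Big[&\gamma_n(\mathfrak b_n-\mathfrak b_n')\phi_n(x)\phi_n'(y)+(\gamma_{n-1}\mathfrak a_n-\gamma_n\mathfrak a_n')\phi_n(x)\phi_{n-1}'(y)\\&+(\gamma_n\mathfrak a_n-\gamma_{n-1}\mathfrak a_n')\phi_{n-1}(x)\phi_n'(y)\Big].\end{aligned}$$
Since $|\mathfrak a_n-\mathfrak a_n'|+|\mathfrak b_n-\mathfrak b_n'|\lesssim\tau$, the right side is $O\big(N^{-1}(\tau\cdot N/\tau+N)\big)=O(1)$. This proves (7.2). ∎

## 8. The lower bounds in Theorem 3

We use a truncated second moment argument on finitely many scales, in the spirit of Kistler [Ki] and Berestycki [Be].

Fix $0<\gamma<\gamma'<1$, and put
$$\lambda=\frac{2\gamma'}\sigma,\qquad\vartheta=\frac{\sigma^2\lambda^2}2=2\gamma'^2<2 .$$
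Choose $\varepsilon>0$ small, and then an integer $J$ large. Set
$$\delta=\frac{1-\varepsilon}J,\qquad p_j=N^{j\delta},\qquad p=p_J=N^{1-\varepsilon}.$$
In exponents, $O(\delta)$ denotes an absolute multiple of $\delta$, valid for large $N$.

Let $V$ be the set of vertices that lie in the square concentric with $\mathcal S$ and of half its side, and whose row index is divisible by $\lceil\log^2N\rceil$. Then $|V|=N^{2-o(1)}$.

For $v\in V$, take $\chi$ and $\varphi_{p_j}$ centred at $v$ on its row, and define
$$X_v^j=\bar X_{\chi-\varphi_{p_j}},\qquad0\le j\le J .$$
This variable depends only on sites within distance $p_j$ of $v$. By Proposition 6.2, Lemma 6.3 and (7.1), for fixed real $\lambda_0,\dots,\lambda_J$ and uniformly in $v$,
$$\log\mathbb E\exp\Big(\lambda_0X_v^0+\sum_{j=1}^J\lambda_j(X_v^j-X_v^{j-1})\Big)=\Big(\frac{\sigma^2\delta}2\sum_{j=1}^J\lambda_j^2+o(1)\Big)\log N.\tag{8.1}$$

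Let $\mathcal G_v$ be the event that $|X_v^j-\lambda\sigma^2\log p_j|\le\delta\log N$ for all $j\le J$. Define
$$Z_v=\frac{e^{\lambda X_v^J}}{\mathbb Ee^{\lambda X_v^J}}\,1_{\mathcal G_v},\qquad Z=\frac1{|V|}\sum_{v\in V}Z_v .$$
By (8.1), $Z_v\le p^\vartheta N^{O(\delta)}$.

**First moment.** Tilt the law by $e^{\lambda X_v^J}$. By (8.1), under the tilted law the variable $X_v^j-\lambda\sigma^2\log p_j$ has log-Laplace transform at most $(\sigma^2t^2/2+o(1))\log N$ at each fixed $t$. Chernoff's bound with $t=\pm\delta/\sigma^2$ shows that the tilted probability of $\mathcal G_v$ tends to $1$. Hence $\mathbb EZ\to1$.

**Second moment.** Let $v,v'\in V$ be at distance $d$.

If $d\ge10p_{J+1}$, Lemma 7.1 gives $\mathbb EZ_vZ_{v'}\le1+O(N^{-\delta})$.

Suppose next that $10p_j\le d<10p_{j+1}$ with $1\le j\le J$. Remove the scales near $d$ from $X_v^J$ by setting
$$X'=X_v^j+X_v^J-X_v^{\min(j+2,J)}.$$
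The test function of $X'$ vanishes at distances between $p_j$ and $p_{j+2}/2$ from $v$. Its support is therefore at distance at least $p_j$ from the support of the test function of $X_{v'}^j$. Lemma 7.1 and (8.1) give
$$\mathbb Ee^{\lambda X'+\lambda X_{v'}^j}\le p^\vartheta p_j^\vartheta N^{o(1)}.$$
On $\mathcal G_v\cap\mathcal G_{v'}$,
$$e^{\lambda X_v^J+\lambda X_{v'}^J}\le e^{\lambda X'+\lambda X_{v'}^j}\,(p/p_j)^{2\vartheta}N^{O(\delta)}.$$
Dividing by the normalization $p^{2\vartheta}N^{o(1)}$, we obtain
$$\mathbb EZ_vZ_{v'}\le(p/p_j)^\vartheta N^{O(\delta)}.\tag{8.2}$$

If $d<10p_1$, then (8.2) holds with $j=0$, because $Z_v\le p^\vartheta N^{O(\delta)}$ and $\mathbb EZ_{v'}\le1$.

The proportion of pairs with $d<10p_{j+1}$ is at most $(p_j/N)^2N^{O(\delta)}$. Since $\vartheta<2$,
$$\mathbb EZ^2\le1+o(1)+N^{O(\delta)}\sum_{j=0}^J\Big(\frac{p_j}N\Big)^2\Big(\frac p{p_j}\Big)^\vartheta\le1+o(1)+(J+1)N^{-2\varepsilon+O(\delta)}.$$
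For $J$ large in terms of $\varepsilon$, the right side tends to $1$. So $Z\to1$ in probability. By the pointwise bound on $Z_v$, with probability tending to one the event $\mathcal G_v$ holds for at least $N^{2-\vartheta-O(\delta)}$ vertices $v\in V$.

**The omitted large scales.** We have
$$H(v)-\mathbb EH(v)=X_v^J+\bar X_{\varphi_p}.$$
The function $\varphi_p$ is $\theta_p-\theta_\ell$ plus a negligible function. So Proposition 6.2 gives $\psi_{\varphi_p}(t)=(\sigma^2t^2\varepsilon/2+o(1))\log N$. By Chernoff's bound and a union bound, with probability tending to one,
$$|\bar X_{\varphi_p}|\le3\sigma\sqrt\varepsilon\log N\qquad\text{for all }v\in V.$$

Combining this with Theorem 1, with probability tending to one at least $N^{2-2\gamma'^2-O(\delta)}$ vertices satisfy
$$H(v)-h(v)\ge\big(2\sigma\gamma'(1-\varepsilon)-\delta-3\sigma\sqrt\varepsilon\big)\log N-C_0\ge2\sigma\gamma\log N,$$
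provided $\varepsilon$ and $\delta$ are small. Letting $\gamma'\downarrow\gamma$ and $\delta\downarrow0$ gives the lower bound on the number of vertices in Theorem 3(ii). The same argument with all test functions negated treats $h-H$.

Since $\gamma<1$ is arbitrary, $\max_v|H(v)-h(v)|\ge(2\sigma-o(1))\log N$ with probability tending to one. Together with Section 6.4, this proves Theorem 3. ∎

## References

* [ABB] L.-P. Arguin, D. Belius, P. Bourgade, *Maximum of the characteristic polynomial of random unitary matrices*, Comm. Math. Phys. 349 (2017).
* [AH] A. Aggarwal, J. Huang, *Edge statistics for lozenge tilings of polygons, II: Airy line ensemble*, arXiv:2108.12874.
* [Ba] Z. D. Bai, *Convergence rate of expected spectral distributions of large random matrices, I*, Ann. Probab. 21 (1993).
* [BB] A. Borodin, D. Boyarchenko, *Distribution of the first particle in discrete orthogonal polynomial ensembles*, Comm. Math. Phys. 234 (2003).
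* [BD] J. Breuer, M. Duits, *The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles*, Adv. Math. 265 (2014).
* [Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).
* [BE] M. Bergère, B. Eynard, *Determinantal formulae and loop equations*, arXiv:0901.3273.
* [BF] P. Bourgade, H. Falconet, *Liouville quantum gravity from random matrix dynamics*, arXiv:2206.03029.
* [BGG] A. Borodin, V. Gorin, A. Guionnet, *Gaussian asymptotics of discrete β-ensembles*, Publ. Math. IHÉS 125 (2017).
* [BKMM] J. Baik, T. Kriecherbauer, K. T.-R. McLaughlin, P. D. Miller, *Discrete Orthogonal Polynomials: Asymptotics and Applications*, Ann. of Math. Studies 164, 2007.
* [BoGG] G. Borot, V. Gorin, A. Guionnet, *Macroscopic asymptotics in discrete beta-ensembles and random tilings*, arXiv:2601.16377.
* [CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, Duke Math. J. 170 (2021).
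* [CLP] H. Cohn, M. Larsen, J. Propp, *The shape of a typical boxed plane partition*, New York J. Math. 4 (1998), 137–165.
* [Go] V. Gorin, *Nonintersecting paths and the Hahn orthogonal polynomial ensemble*, Funct. Anal. Appl. 42 (2008).
* [H1] J. Huang, *Edge statistics for lozenge tilings of polygons, I: Concentration of height function on strip domains*, arXiv:2108.12872.
* [H2] J. Huang, *Height fluctuations of lozenge tilings of polygons*, arXiv:2609.04789.
* [Jo] K. Johansson, *Non-intersecting paths, random tilings and random matrices*, Probab. Theory Related Fields 123 (2002).
* [Ki] N. Kistler, *Derrida's random energy models*, in Lecture Notes in Math. 2143, Springer, 2015.
* [KLS] R. Koekoek, P. Lesky, R. Swarttouw, *Hypergeometric Orthogonal Polynomials and Their q-Analogues*, Springer, 2010.
* [LT] B. Laslier, F. Toninelli, *Lozenge tilings, Glauber dynamics and macroscopic shape*, Comm. Math. Phys. 338 (2015).
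* [Pe] L. Petrov, *Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field*, Ann. Probab. 43 (2015).
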